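\documentclass[11pt,leqno,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\pagestyle{plain}

\title{Sharp Lower Bounds for All the Gaps\\ of a Convex Domain in the Sphere
\thanks{2020 Mathematics Subject Classification Primary 35P15; Secondary 35J10, 53C21, 53E10}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, among convex domains in $S^n$, the hemisphere minimizes every gap $\lambda_j-\lambda_1$ of the Dirichlet eigenvalues. More precisely, we bound $\lambda_j-\lambda_1$ from below in terms of $j$, $n$ and $\lambda_1$. The bound holds for a class of Schr\"odinger operators, in which it is attained for all $j$ at once and for every value of $\lambda_1$. The proof constructs a $1$-Lipschitz map that carries a model measure on the hemisphere to the ground state measure.
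\end{abstract}

\section{Introduction}\label{sec-intro}

This paper determines the best lower bound, in terms of $\lambda_1$, for each gap $\lambda_j-\lambda_1$ of the problem
\begin{equation}\label{basic}
-\Delta u+Vu=\lambda u\quad\textrm{in }\Omega,\qquad u=0\quad\textrm{on }\partial\Omega,
\end{equation}
where $\Omega$ is a convex domain in the unit sphere $S^n$, $n\geq2$. By a convex domain we mean a set $\Omega=\Gamma\cap S^n$, where $\Gamma\neq\R^{n+1}$ is a nonempty open convex cone. No smoothness is assumed. The diameter of $\Omega$ is denoted by $d$, so that $d\leq\pi$.

Most earlier work concerns the first gap. For convex domains in $\R^n$ with convex potentials, Singer, Wong, Yau and Yau \cite{swyy} obtained the bound $\pi^2/(4d^2)$, and Yu and Zhong \cite{yz} obtained $\pi^2/d^2$. Lee and Wang \cite{lw} treated the Laplacian on $S^n$. Ling \cite{ling} added the term $\frac{31}{50}\alpha$, where $\alpha$ is the infimum of the Hessian of $-\ln f$ and $f$ is the positive first eigenfunction. Andrews and Clutterbuck \cite{ac} proved van den Berg's conjectured bound $3\pi^2/d^2$ in $\R^n$, and Amato, Bucur and Fragal\`a \cite{abf} made it quantitative. The same bound holds for the Laplacian on $S^n$ by the work of Seto, Wang and Wei \cite{sww}, He, Wei and Zhang \cite{hwz}, and Dai, Seto and Wei \cite{dsw}. See \cite{cwy} for potentials on $S^n$ and \cite{cho} for recent work on $\mathbb{CP}^n$.

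On the sphere these estimates leave two questions. First, the bound $3\pi^2/d^2$ is sharp only as $d\to0$. On the hemisphere it equals $3$, while the gap is $n+2$. Second, the methods do not distinguish $\lambda_j$ from $\lambda_2$, and we know of no sharp lower bound for the higher gaps. We answer both with one inequality.

Call $V\geq0$ \emph{admissible} if $|x|^{-2}V(x/|x|)$ is convex on $\Gamma$. Examples are $V=0$ and the sums $\sum c_i\langle x,v_i\rangle^{-2}$ with $c_i\geq0$ and $\langle x,v_i\rangle>0$ on $\Omega$. Let $\lambda_1<\lambda_2\leq\cdots$ be the eigenvalues of (\ref{basic}), repeated according to multiplicity. Since $\Omega$ lies in a hemisphere, $\lambda_1\geq n$, and we can define $k\geq1$ by
\begin{equation}\label{k-def}
\lambda_1=k(k+n-1).
\end{equation}
Let $\ell_j$ be the least integer $\ell\geq0$ with $\binom{n+\ell}{n}\geq j$. Thus $\ell_1,\ell_2,\dots$ lists the degrees of the monomials in $n$ variables. We write points of $S^n$ as $(x',y)\in\R^n\times\R$ and put $S^n_+=\{y>0\}$.

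\begin{theorem}\label{main-thm}
Let $\Omega$ be a convex domain in $S^n$ and let $V$ be admissible. Then
\begin{equation}\label{main}
\lambda_j-\lambda_1\geq\ell_j(\ell_j+n-1+2k)\qquad\textrm{for all }j\geq1.
\end{equation}
For each $k\geq1$, equality holds for all $j$ when $\Omega=S^n_+$ and $V=k(k-1)/y^2$. For $j=2$ the estimate reads
\begin{equation}\label{first}
\lambda_2-\lambda_1\geq n+2k=1+\sqrt{(n-1)^2+4\lambda_1},
\end{equation}
and equality holds in \textup{(\ref{first})} if and only if $d=\pi$.
\end{theorem}

\begin{corollary}\label{cor1}
For the Dirichlet Laplacian on any convex domain $\Omega\subset S^n$,
\[
\lambda_j(\Omega)-\lambda_1(\Omega)\geq\lambda_j(S^n_+)-\lambda_1(S^n_+)\qquad\textrm{for all }j.
\]
\end{corollary}

\begin{corollary}\label{cor2}
Let $k$ be given by \textup{(\ref{k-def})} with $V=0$, and let $s\geq0$. The harmonic functions in $\Gamma$ that vanish continuously on $\partial\Gamma$ and are $O(|x|^{k+s})$ at infinity form a space of dimension at most $\binom{n+\lfloor s\rfloor}{n}$. Equality holds for a half-space.
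\end{corollary}

Theorem \ref{main-thm} is derived from a spherical analogue of Caffarelli's contraction theorem \cite{caf}. For $a\geq0$ let $\sigma_a$ be the probability measure on $S^n_+$ with density proportional to $y^a$.

\begin{theorem}\label{transport-thm}
Let $a\geq0$ be a real number, and let $p>0$ be concave and homogeneous of degree one on $\Gamma$. Let $\mu$ be the probability measure on $\Omega$ with density proportional to $p^a$. Then there is a $1$-Lipschitz map $T:\overline{S^n_+}\to\overline\Omega$ with $T_\#\sigma_a=\mu$.
\end{theorem}

\noindent\textit{Remark 1.} The bound (\ref{first}) exceeds $3\pi^2/d^2$ whenever $d^2>3\pi^2/(n+2k)$, and so for every domain with $d^2>3\pi^2/(n+2)$. It does not replace $3\pi^2/d^2$ for small round domains. Admissible potentials are convex along geodesics, but Theorem \ref{main-thm} does not cover all convex potentials. Some restriction is necessary, since adding a constant to $V$ changes $k$ and not the gaps.

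\medskip
\noindent\textit{Remark 2.} Lemma \ref{concave-lemma} below gives $\alpha\geq k$ for the constant of \cite{ling}. With that lemma, (\ref{first}) also follows from the Lichnerowicz estimate for weighted manifolds. The main content of Theorem \ref{main-thm} lies in the higher eigenvalues. A Ricci lower bound alone does not give a comparison with the sphere for all eigenvalues; see Donnelly \cite{don}.

\medskip
Several ideas in the proof come from earlier work. Kim and E.~Milman \cite{km} produced contractions from a flow, and E.~Milman \cite{mil} used contractions to compare whole spectra. Beck and Jerison \cite{bj} asked for a contraction theorem on the hemisphere. Gerhardt \cite{ger} and Makowski and Scheuer \cite{ms} proved that the inverse mean curvature flow takes a strictly convex hypersurface of the sphere to an equator. The use of that flow to produce area-preserving contractions is, as far as we know, due to Han and Zhu \cite{hz}. We use no result of \cite{hz}, and we claim no priority for the unweighted case $a=0$ of Theorem \ref{transport-thm}. For integer $a$ one can pass to hypersurfaces of revolution and use the same flow.

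The gap problem, however, requires $a=2k$, which is an arbitrary real number, and the natural weighted flow is then singular along a wall. We remove the singularity by truncating the normal vector instead of the weight. The truncated flow is smooth and preserves convexity. It preserves the normalized weighted measure up to an error that is bounded by an integral over the region swept out.

Section \ref{sec-proofs} proves the theorems from three lemmas. The lemmas are proved in Section \ref{sec-lemmas}.

\section{Proof of the Main Theorems}\label{sec-proofs}

The first lemma puts the ground state into the setting of Theorem \ref{transport-thm}. The second describes the model.

\begin{lemma}\label{concave-lemma}
Let $V$ be admissible and let $f>0$ be a first eigenfunction of \textup{(\ref{basic})}. Then $p(x)=|x|\,f(x/|x|)^{1/k}$ is concave on $\Gamma$.
\end{lemma}

\begin{lemma}\label{model-lemma}
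Let $\gamma_j=\ell_j(\ell_j+n-1+a)$. The space $L^2(\sigma_a)$ has an orthonormal basis of polynomials $P_j(x')$ of degree $\ell_j$ with
\[
\Delta P_j+a\,\nabla\ln y\cdot\nabla P_j=-\gamma_jP_j .
\]
Every Lipschitz function $v$ on $\overline{S^n_+}$ satisfies
\begin{equation}\label{bessel}
\int|\nabla v|^2\,d\sigma_a\geq\sum_j\gamma_j\Big(\int vP_j\,d\sigma_a\Big)^2.
\end{equation}
\end{lemma}

For the third lemma we add one dimension. Write $\R^{n+2}=\R^{n+1}\times\R$. Let $e$ be the last coordinate vector, $y=\langle X,e\rangle$, and let $R$ be the reflection $y\mapsto-y$. A closed connected smooth hypersurface $\Sigma\subset S^{n+1}$ is \emph{strictly convex} if its second fundamental form $h$ is positive definite. It then bounds a convex body in an open hemisphere \cite{dw}. Let $\nu$ be its outward normal, $H=\operatorname{tr}h$, and
\[
w=\langle\nu,e\rangle,\qquad dm_\Sigma=|y|^a\,dS.
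\]
We call $\Sigma$ \emph{symmetric} if $R\Sigma=\Sigma$. In that case $w/y$ is a smooth nonnegative function on $\Sigma$, by Lemma \ref{ratio-lemma} below.

\begin{lemma}\label{flow-lemma}
Let $\Sigma_0$ be strictly convex and symmetric, let $M=\max_{\Sigma_0}(H+aw/y)$, and let $\epsilon>0$. There are $t_*<\infty$ and a smooth family of embeddings $X_t:\Sigma_0\to S^{n+1}$, $0\leq t<t_*$, commuting with $R$, such that $X_0$ is the inclusion, $\partial_tX=\varphi\nu$ with $\varphi>0$, and the following hold.
\begin{enumerate}
\item Each $\Sigma_t=X_t(\Sigma_0)$ is strictly convex.
\item On $\Sigma_t$ we have $\ 0\leq\varphi\,(H+aw/y)-1\leq a\varphi\min(M,2\epsilon/|y|)$.
\item There are an equator $E$ through $\pm e$ and diffeomorphisms $Q_t:E\to\Sigma_t$, commuting with $R$, which converge in $C^1$ to the inclusion as $t\to t_*$.
\end{enumerate}
\end{lemma}

We identify an equator through $\pm e$ with $S^n$ by an isometry that preserves $y$. Let $\tilde\sigma_a$ be the probability measure on $S^n$ with density proportional to $|y|^a$.

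\begin{theorem}\label{hyp-thm}
Let $\Sigma_0\subset S^{n+1}$ be strictly convex and symmetric. There is a $1$-Lipschitz map $T:S^n\to\Sigma_0$, commuting with $R$, such that
\[
T_\#\tilde\sigma_a=m_{\Sigma_0}/m_{\Sigma_0}(\Sigma_0).
\]
\end{theorem}

\begin{proof}
Fix $\epsilon>0$ and take the flow of Lemma \ref{flow-lemma}. Put $m_t=m_{\Sigma_t}$ and $A(t)=m_t(\Sigma_t)$. The induced metric satisfies $\partial_tg=2\varphi h\geq0$. So $X_t^{-1}:\Sigma_t\to\Sigma_0$ does not increase lengths.

Since $\partial_ty=\varphi w$, we have along the flow
\[
\partial_t(|y|^a\,dS)=\varphi\,(H+aw/y)\,|y|^a\,dS .
\]
The first inequality in part 2 of the lemma gives
\begin{equation}\label{lower}
(X_t^{-1})_\#m_t\geq e^t\,m_0 .
\end{equation}
The second gives
\[
A'(t)\leq A(t)+a\int_{\Sigma_t}\min(M,2\epsilon/|y|)\,|y|^a\,\varphi\,dS .
\]
The hypersurfaces $\Sigma_t$ move strictly outward, so they are disjoint, and $\varphi\,dS\,dt$ is the volume element of the region they sweep out. Hence
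\begin{equation}\label{upper}
e^{-t}A(t)\leq A(0)+\eta_\epsilon,\qquad
\eta_\epsilon=a\int_{S^{n+1}}\min(M,2\epsilon/|y|)\,|y|^a\,d\mathrm{vol}.
\end{equation}
The constant $M$ does not depend on $\epsilon$, so $\eta_\epsilon\to0$ as $\epsilon\to0$.

Consider the maps $X_t^{-1}\circ Q_t:S^n\to\Sigma_0$. They commute with $R$. By part 3, their Lipschitz constants are at most $1+o(1)$ as $t\to t_*$, and $(Q_t)_\#\tilde\sigma_a-m_t/A(t)$ tends to zero in total variation. A subsequence converges uniformly to a $1$-Lipschitz map $T_\epsilon$. By (\ref{lower}) and (\ref{upper}),
\[
(T_\epsilon)_\#\tilde\sigma_a\geq\frac{m_0}{A(0)+\eta_\epsilon}.
\]
Let $T$ be a uniform limit of $T_\epsilon$ along a sequence $\epsilon\to0$. Then $T_\#\tilde\sigma_a\geq m_0/A(0)$. Both sides are probability measures, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transport-thm}]
For $\delta>0$ let $C_\delta$ be the closure of
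\[
\{(x,y):x\in\Gamma,\ |y|<\delta p(x)\}.
\]
It is a convex cone in $\R^{n+2}$ with nonempty interior, invariant under $R$. Put $\Sigma^\delta=\partial C_\delta\cap S^{n+1}$.

Fix a continuous function $\theta\geq0$, not identically zero, with compact support in $(0,1)$. For a convex cone $C$ with $\Sigma=\partial C\cap S^{n+1}$ and a continuous function $\zeta$ on $S^{n+1}$, polar coordinates give
\begin{equation}\label{polar}
\int_\Sigma\zeta\,|y|^a\,dS=c\int_{\partial C}\zeta(X/|X|)\,|y|^a\,\theta(|X|)\,d\mathcal H^{n+1},
\end{equation}
where $c$ depends only on $n$, $a$ and $\theta$.

We first show that the conclusion of Theorem \ref{hyp-thm} holds for $\Sigma^\delta$. Choose a unit vector $b\perp e$ with $\langle X,b\rangle\geq0$ on $C_\delta$. The cones $C_\delta\cap\{\langle X,b\rangle\geq|X|/i\}$ converge to $C_\delta$ as $i\to\infty$. For large $i$ their sections by $\{\langle X,b\rangle=1\}$ are $R$-invariant convex bodies. These can be approximated by smooth $R$-invariant bodies with positive curvature \cite[\S3.4]{sch}.

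Thus $C_\delta$ is a limit of cones over strictly convex symmetric hypersurfaces. The boundary measure of a convex body is weakly continuous under Hausdorff convergence \cite[\S4.2]{sch}. Applying this to the intersections with the unit ball and using (\ref{polar}), we see that the measures $|y|^adS$ converge weakly. Theorem \ref{hyp-thm} and the Arzel\`a--Ascoli theorem now give a $1$-Lipschitz map $T_\delta:S^n\to\Sigma^\delta$ that commutes with $R$ and carries $\tilde\sigma_a$ to the normalized measure $|y|^adS$ on $\Sigma^\delta$.

Now let $\delta\to0$. Let $B$ be the unit ball of $\R^{n+1}$. On $\Gamma\cap B$ the function $p$ is bounded. Its gradient is integrable there, because its variation along any line is at most $2\sup p$. The boundary of $C_\delta$ consists of the two graphs $y=\pm\delta p(x)$ and a part lying over $\partial\Gamma$. The latter contributes $O(\delta^{1+a})$ to (\ref{polar}). On the graphs,
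\[
|y|^a\,d\mathcal H^{n+1}=\delta^ap^a\sqrt{1+\delta^2|\nabla p|^2}\,dx .
\]
By dominated convergence, the normalized measures on $\Sigma^\delta$ converge weakly to $\mu$, regarded as a measure on $\Omega\times\{0\}$.

A subsequence of the $T_\delta$ converges uniformly to a $1$-Lipschitz map $T:S^n\to\overline\Omega\times\{0\}$ with $T_\#\tilde\sigma_a=\mu$. This map satisfies $T\circ R=R\circ T=T$. Its restriction to $\overline{S^n_+}$ therefore carries $\sigma_a$ to $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Normalize $f$ in $L^2$ and put $d\mu=f^2\,dS$ and $a=2k$. By Lemma \ref{concave-lemma} and Theorem \ref{transport-thm}, there is a $1$-Lipschitz map $T$ with $T_\#\sigma_a=\mu$.

\emph{The inequality.} The potential is locally Lipschitz, so $f\in C^2(\Omega)$. For $v\in C^1_c(\Omega)$, integration by parts gives
\[
\int_\Omega\big(|\nabla(vf)|^2+(V-\lambda_1)v^2f^2\big)\,dS=\int|\nabla v|^2\,d\mu .
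\]
The functions $vf$ form a core for the quadratic form of (\ref{basic}). Hence
\begin{equation}\label{minmax}
\lambda_j-\lambda_1=\inf_{W}\ \max_{0\neq v\in W}\ \frac{\int|\nabla v|^2\,d\mu}{\int v^2\,d\mu},
\end{equation}
where $W$ ranges over the $j$-dimensional subspaces of $C^1_c(\Omega)$.

For $v\in C^1_c(\Omega)$ the function $v\circ T$ is Lipschitz, and
\begin{equation}\label{pull}
\int(v\circ T)^2\,d\sigma_a=\int v^2\,d\mu,\qquad|\nabla(v\circ T)|\leq|\nabla v|\circ T\quad\textrm{a.e.}
\end{equation}
Given $W$, choose $0\neq v\in W$ such that $v\circ T$ is orthogonal to $P_1,\dots,P_{j-1}$. By (\ref{pull}) and (\ref{bessel}),
\[
\int|\nabla v|^2\,d\mu\geq\int|\nabla(v\circ T)|^2\,d\sigma_a\geq\gamma_j\int v^2\,d\mu .
\]
With (\ref{minmax}) this proves (\ref{main}).

\emph{Sharpness.} Let $\Omega=S^n_+$ and $V=k(k-1)/y^2$, which is admissible. Then $y^k$ is a positive eigenfunction with eigenvalue $k(k+n-1)$. By Lemma \ref{model-lemma}, the functions $y^kP_j$ are eigenfunctions with eigenvalues $k(k+n-1)+\gamma_j$. They form a complete orthogonal system, so equality holds in (\ref{main}) for all $j$.

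\emph{Equality in \textup{(\ref{first})}.} Suppose that $\lambda_2-\lambda_1=n+2k=\gamma_2$. Let $f_2$ be a second eigenfunction and $v=f_2/f$. Then $v$ is a limit of functions in $C^1_c(\Omega)$ for the norm $(\int(|\nabla v|^2+v^2)\,d\mu)^{1/2}$. Consequently (\ref{pull}) holds for $v$, and (\ref{bessel}) holds for $v\circ T$.

The function $v\circ T$ has mean zero and Rayleigh quotient at most $\gamma_2$. So $v\circ T=\langle x',c\rangle$ for some $c\in\R^n$, and we may assume $|c|=1$. Moreover equality holds almost everywhere in (\ref{pull}), that is,
\[
|\nabla v|^2\circ T=1-\langle x',c\rangle^2=(1-v^2)\circ T .
\]
Since $T_\#\sigma_a=\mu$, we conclude that $|\nabla v|^2=1-v^2$ on $\Omega$, that $\sup v=1$, and that $\inf v=-1$. Then $\sin^{-1}v$ is $1$-Lipschitz on the convex domain $\Omega$ and has oscillation $\pi$. Therefore $d=\pi$.

Conversely, suppose that $d=\pi$. Then $\overline\Gamma$ contains a line $\R c$, and $\Gamma+\R c=\Gamma$. A positive concave function on a line is constant, so $U=p^k$ is invariant under translation along $c$. By (\ref{k-def}), $U$ solves $\Delta U=|x|^{-2}V(x/|x|)\,U$ in $\Gamma$. Hence so does $\langle x,c\rangle U$, which is homogeneous of degree $k+1$. It follows that $\langle x,c\rangle f$ is an eigenfunction of (\ref{basic}) with eigenvalue $(k+1)(k+n)=\lambda_1+n+2k$. So equality holds in (\ref{first}).
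\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
The right side of (\ref{main}) is nondecreasing in $k$. For $k=1$ it is the $j$-th gap of the Laplacian on $S^n_+$. This proves Corollary \ref{cor1}.

For Corollary \ref{cor2}, write $\lambda_j=k_j(k_j+n-1)$ with $k_j>0$. Then (\ref{main}) says that $k_j\geq k+\ell_j$. Expand a harmonic function of the stated kind in the eigenfunctions $f_j$ of $\Omega$ on each sphere $|x|=r$. The $j$-th coefficient solves Euler's equation and is bounded near $r=0$, so it is a multiple of $r^{k_j}$. By the growth condition it vanishes unless $k_j\leq k+s$. This requires $\ell_j\leq s$, which holds for exactly $\binom{n+\lfloor s\rfloor}{n}$ indices. For a half-space, $k_j=1+\ell_j$.
\end{proof}

\section{Estimates for the Flow and Other Lemmas}\label{sec-lemmas}

\begin{proof}[Proof of Lemma \ref{concave-lemma}]
Let $U(x)=|x|^kf(x/|x|)$ and $\widetilde V(x)=|x|^{-2}V(x/|x|)$. By (\ref{k-def}), $\Delta U=\widetilde VU$ in $\Gamma$. For $\tau>0$ the function $U_\tau=Ue^{-\tau|x|^2/2}$ therefore satisfies
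\[
\big(-\Delta+\widetilde V+\tau^2|x|^2\big)U_\tau=\tau(2k+n+1)\,U_\tau .
\]
It is positive and lies in the Dirichlet form domain of this operator on $\Gamma$. So it is the ground state.

By the theorem of Brascamp and Lieb \cite[Theorem 6.1]{bl}, the Dirichlet ground state of a convex potential on a bounded convex domain is log-concave. Exhaust $\Gamma$ by bounded convex domains with closures in $\Gamma$. Their normalized ground states converge in $L^2$ to a multiple of $U_\tau$, so $U_\tau$ is log-concave. Letting $\tau\to0$, we find that $U$ is log-concave. Thus $\{p\geq1\}=\{U\geq1\}$ is convex. A positive function that is homogeneous of degree one and has this property is concave.
\end{proof}

\begin{proof}[Proof of Lemma \ref{model-lemma}]
Let $L=\Delta+a\nabla\ln y\cdot\nabla$ and $D=x'\cdot\nabla_{x'}$. For a polynomial $P(x')$ we have $\nabla y\cdot\nabla P=-y\,DP$ on the sphere, and
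\[
LP=\Delta_{x'}P-D(D+n-1+a)P .
\]
The normal derivative of $P$ vanishes on $\{y=0\}$. So for Lipschitz $v$,
\begin{equation}\label{weak}
\int\nabla P\cdot\nabla v\,d\sigma_a=-\int v\,LP\,d\sigma_a .
\end{equation}
In particular $L$ is symmetric on polynomials, and it preserves the space $\mathcal P_\ell$ of those of degree at most $\ell$. On the orthogonal complement of $\mathcal P_{\ell-1}$ in $\mathcal P_\ell$ it therefore acts as $-\ell(\ell+n-1+a)$. Polynomials are dense in $L^2(\sigma_a)$, and this gives the basis.

By (\ref{weak}), the fields $\gamma_j^{-1/2}\nabla P_j$, $j\geq2$, are orthonormal in $L^2(\sigma_a)$. Bessel's inequality for $\nabla v$ is (\ref{bessel}).
\end{proof}

On a hypersurface of $S^{n+1}$, the Gauss and Weingarten formulas and the Codazzi equation give
\begin{equation}\label{yw}
y_{ij}=-w\,h_{ij}-y\,g_{ij},\qquad w_i=h_i^jy_j,\qquad
w_{ij}=\nabla h_{ij}\cdot\nabla y-w\,(h^2)_{ij}-y\,h_{ij}.
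\end{equation}
Simons' identity reads
\begin{equation}\label{simons}
H_{ij}=\Delta h_{ij}-H(h^2)_{ij}+(|h|^2-n)h_{ij}+Hg_{ij}.
\end{equation}
Under a flow $\partial_tX=\varphi\nu$ we have
\begin{equation}\label{evol}
\partial_t\nu=-\nabla\varphi-\varphi X,\qquad
\partial_th^i_j=-\nabla^i\nabla_j\varphi-\varphi\,(h^2)^i_j-\varphi\,\delta^i_j .
\end{equation}

\begin{lemma}\label{ratio-lemma}
Let $\Sigma$ be strictly convex and symmetric, with principal curvatures at most $K$. Then $w/y$ extends smoothly to $\Sigma$, and $0\leq w/y\leq K$.
\end{lemma}

\begin{proof}
At a point with $y=0$ the normal is fixed by $R$. So $w=0$ and $\nabla y=e$ there. Hence $\rho=w/y$ is smooth, and $\rho=h(e,e)$ on $\{y=0\}$. For $X\in\Sigma$, the point $RX$ lies in the convex body. So $0\geq\langle\nu,RX\rangle=-2yw$, and $\rho\geq0$.

Suppose that $\rho$ attains its maximum at a point with $y\neq0$, say $y>0$. There $\nabla w=\rho\nabla y$. If $\nabla y\neq0$, then $\rho$ is a principal curvature by (\ref{yw}). If $\nabla y=0$, then (\ref{yw}) gives
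\[
0\geq y\,\nabla^2\rho=\nabla^2w-\rho\nabla^2y=-(h-\rho g)(wh+yg).
\]
The two factors commute and the second is positive definite, so $h\geq\rho g$. In all cases $\rho\leq K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flow-lemma}]
\emph{Step 1. The equation.} Choose a smooth odd function $G$ with
\[
G=0\ \textrm{ on }[-\epsilon,\epsilon],\qquad0\leq G'\leq1,\qquad G'=1\ \textrm{ on }[2\epsilon,\infty).
\]
Then $s-2\epsilon\leq G(s)\leq s$ for $s\geq0$. The function $\max(G,0)$ is smooth and nonnegative, with bounded second derivative. Therefore
\begin{equation}\label{glaeser}
(G')^2\leq2\sup|G''|\cdot|G| .
\end{equation}
Choose also a smooth even function $\chi$ with values in $[0,1]$, equal to $0$ near $0$ and to $1$ for $|y|\geq\epsilon/(4M)$. We solve
\begin{equation}\label{flow}
\partial_tX=\varphi\nu,\qquad\varphi=\frac1F,\qquad F=H+\Psi,\qquad\Psi=a\,\frac{\chi(y)\,G(w)}{y}.
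\end{equation}
The term $\Psi$ is a smooth function of the position and the normal. So (\ref{flow}) is a smooth parabolic equation wherever $F>0$. It has a unique solution for a short time, and by uniqueness the solution commutes with $R$. Initially $0<F\leq M$.

Let $[0,t_*)$ be the largest interval on which the solution is smooth, $\Sigma_t$ is strictly convex, and $F<2M$. On this interval $\Psi\geq0$, so the principal curvatures are less than $2M$. By Lemma \ref{ratio-lemma}, $|w|\leq2M|y|$. Hence $G(w)$ and $G'(w)$ vanish on $\{|y|<\epsilon/(2M)\}$, and the cutoff $\chi$ has no effect:
\[
\Psi=a\,G(w)/y\qquad\textrm{on }\Sigma_t .
\]
In particular $1/|y|$ is bounded wherever it occurs below.

\emph{Step 2. The upper bound for $F$.} Put
\[
\mathcal L=\partial_t-\varphi^2\Big(\Delta+\frac{aG'(w)}{y}\,\nabla y\cdot\nabla\Big).
\]
From (\ref{evol}),
\[
\partial_tH=-\Delta\varphi-(|h|^2+n)\varphi,\qquad
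\partial_tw=-\nabla y\cdot\nabla\varphi-\varphi y,\qquad\partial_ty=\varphi w .
\]
Therefore
\begin{equation}\label{Lphi}
\mathcal L\varphi=\Big(|h|^2+n+aG'(w)+\Psi\,\frac wy\Big)\varphi^3\geq0 .
\end{equation}
By the maximum principle $F\leq M$. It follows that
\begin{equation}\label{bounds}
0<h\leq Mg,\qquad0\leq w/y\leq M .
\end{equation}
Since
\[
\varphi\,(H+aw/y)-1=a\varphi\,\frac{w-G(w)}{y},
\]
part 2 of the lemma follows. The outward speed is at least $1/M$, and each $\Sigma_t$ bounds a body in a hemisphere. So $t_*<\infty$.

\emph{Step 3. Strict convexity is not lost.} Let $\kappa(t)$ be the minimum over $\Sigma_t$ of the smallest principal curvature. We show that
\begin{equation}\label{kappa}
\kappa'\geq-C\kappa\qquad\textrm{for almost every }t,
\end{equation}
where $C$ depends only on the data and on upper bounds for $\varphi$ and $|\nabla h|$. In this step $O(\kappa)$ has the same dependence.

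At a point where the minimum is attained, choose an orthonormal frame in which $h$ is diagonal, with entries $\kappa=\kappa_1\leq\dots\leq\kappa_n$. Extend the frame by parallel transport along geodesics from the point. The $(1,1)$ entry of $h^{-1}$ has a maximum there. Hence $\nabla h_{11}=0$ and, using the Codazzi equation,
\[
\Delta h_{11}\geq2\sum_{i,l}\frac{(\nabla_lh_{1i})^2}{\kappa_i}\geq2\sum_i\frac{(\nabla_1h_{ii})^2}{\kappa_i}.
\]
By (\ref{simons}), $H_{11}=\Delta h_{11}+H+O(\kappa)$. By (\ref{yw}),
\[
w_1=O(\kappa),\qquad w_{11}=O(\kappa),\qquad y_{11}=-y+O(\kappa).
\]
Put $q=y_1/y$ if $|y|\geq\epsilon/(2M)$, and $q=0$ otherwise. Then
\[
\Psi_1=-\Psi q+O(\kappa),\qquad\Psi_{11}=2\Psi q^2+\Psi+O(\kappa).
\]
Let
\[
Z=\sum_i\frac{(\nabla_1h_{ii})^2}{\kappa_i}+\Psi q^2 .
\]
Adding the formulas for $H_{11}$ and $\Psi_{11}$, we get
\[
F_{11}\geq2Z+F+O(\kappa).
\]
Since $F=\sum_i\kappa_i+\Psi$ and $\Psi\geq0$, the Cauchy--Schwarz inequality gives
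\[
F_1^2=\Big(\sum_i\nabla_1h_{ii}-\Psi q\Big)^2+O(\kappa)\leq FZ+O(\kappa).
\]
Now (\ref{evol}) yields
\[
\partial_th^1_1=\varphi^2F_{11}-2\varphi^3F_1^2-\varphi(\kappa^2+1)
\geq\varphi^2(2Z+F)-2\varphi^2Z-\varphi-C\kappa=-C\kappa .
\]
This proves (\ref{kappa}).

\emph{Step 4. Convergence in $C^1$.} Let $C_t\subset\R^{n+2}$ be the closed convex cone bounded by the rays through $\Sigma_t$. These cones increase with $t$. Choose $o\in S^{n+1}$ with $o\perp e$, and $r>0$, such that the geodesic ball of radius $r$ about $o$ lies in $C_0$. Then $\langle\nu,o\rangle\leq-\sin r$ on every $\Sigma_t$.

In geodesic polar coordinates about $o$, the hypersurface $\Sigma_t$ is therefore the graph of a function $\rho_t$ on $S^n$ with $r\leq\rho_t\leq\pi-r$ and with gradient bounded independently of $t$. By (\ref{bounds}), $\rho_t$ is bounded in $C^2$. It increases with $t$, so it converges in $C^1$ as $t\to t_*$. The limit is a $C^1$ hypersurface $E$, which spans the boundary of a closed convex cone $C_*\neq\R^{n+2}$ with $RC_*=C_*$.

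Let $Q_t:E\to\Sigma_t$ be the projection along the geodesics from $o$. These maps commute with $R$ and converge in $C^1$ to the inclusion. It remains to show that $E$ is an equator through $\pm e$.

\emph{Step 5. The cone $C_*$ contains a line.} Suppose that it does not. Then there are a unit vector $b$ and a constant $c>0$ such that $z=\langle X,b\rangle\geq2c$ on $C_*\cap S^{n+1}$. By symmetry we may take $b\perp e$. We bound the speed by the device of Tso \cite{tso}.

Let $\zeta=\langle\nu,b\rangle$. We have
\[
\partial_tz=\varphi\zeta,\qquad\Delta z=-H\zeta-nz,\qquad\nabla y\cdot\nabla z=-yz-w\zeta ,
\]
and so
\[
\mathcal Lz=(n+aG')\,z\,\varphi^2+\zeta\Big(\varphi+H\varphi^2+aG'\,\frac wy\,\varphi^2\Big).
\]
By (\ref{glaeser}) and (\ref{bounds}), $aG'w/y\leq C\sqrt{\Psi}\leq C\varphi^{-1/2}$. Also $H\varphi\leq1$. Thus
\[
\mathcal Lz\geq(n+aG')\,z\,\varphi^2-2\varphi-C\varphi^{3/2}.
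\]
From (\ref{Lphi}), (\ref{bounds}) and $|h|\leq F$,
\[
\frac{\mathcal L\varphi}{\varphi}\leq(n+aG')\,\varphi^2+1+M\varphi .
\]
Suppose that the maximum of $\varphi/(z-c)$ over $\Sigma_0\times[0,t]$ is attained at a positive time. At that point
\[
0\leq\frac{\mathcal L\varphi}{\varphi}-\frac{\mathcal Lz}{z-c}
\leq1+M\varphi+\frac{2\varphi+C\varphi^{3/2}-nc\,\varphi^2}{z-c}.
\]
Since $c\leq z-c\leq1$, this bounds $\varphi$ at that point. Hence $\varphi$ is bounded on $[0,t_*)$.

Now $F$ lies between two positive constants and $\rho_t$ is bounded in $C^2$. The scalar equation for $\rho_t$ is thus uniformly parabolic. It is convex in $\nabla^2\rho_t$, because $F$ is an affine function of $\nabla^2\rho_t$. Krylov's $C^{2,\beta}$ estimate \cite[\S5.5]{kry} and the Schauder estimates bound all derivatives up to time $t_*$.

So $E$ is smooth. It is strictly convex by (\ref{kappa}), and $F\leq M$ on it. The solution then continues beyond $t_*$ with all the properties required in Step 1. This contradicts the choice of $t_*$.

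\emph{Step 6. The limit is an equator.} Let $\xi$ be a unit vector with $\R\xi\subset C_*$. Since $C_*\neq\R^{n+2}$, we have $\xi\in E$. The tangent cone of $C_*$ at $\xi$ is the closure of $C_*+\R\xi$, which is $C_*$ itself. As $E$ is $C^1$, this tangent cone is a half-space. So $C_*$ is a half-space. It is invariant under $R$, so its normal is orthogonal to $e$. Thus $E$ is an equator through $\pm e$, and part 3 is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abf} V.~Amato, D.~Bucur and I.~Fragal\`a, \emph{The geometric size of the fundamental gap}, arXiv:2407.01341.

\bibitem{ac} B.~Andrews and J.~Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. 24 (2011), 899--916.

\bibitem{bj} T.~Beck and D.~Jerison, \emph{The Friedland--Hayman inequality and Caffarelli's contraction theorem}, J. Math. Phys. 62 (2021).

\bibitem{bl} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

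\bibitem{caf} L.~A.~Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{cho} G.~Cho, \emph{Log-concavity and fundamental gaps on complex projective domains}, arXiv:2610.35431.

\bibitem{cwy} G.~Cho, G.~Wei and G.~Yang, \emph{Probabilistic method to fundamental gap problems on the sphere}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem{dsw} X.~Dai, S.~Seto and G.~Wei, \emph{Fundamental gap estimate for convex domains on sphere: the case $n=2$}, Comm. Anal. Geom. 29 (2021).

\bibitem{dw} M.~do~Carmo and F.~Warner, \emph{Rigidity and convexity of hypersurfaces in spheres}, J. Differential Geom. 4 (1970), 133--144.

\bibitem{don} H.~Donnelly, \emph{Harmonic functions on manifolds of nonnegative Ricci curvature}, Internat. Math. Res. Notices (2001), 429--434.

\bibitem{ger} C.~Gerhardt, \emph{Curvature flows in the sphere}, J. Differential Geom. 100 (2015), 301--347.

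\bibitem{hz} B.-X.~Han and Z.-N.~Zhu, \emph{Contraction maps generated by inverse mean curvature flow}, preprint, 2026 (cited from memory, for attribution only).

\bibitem{hwz} C.~He, G.~Wei and Q.~S.~Zhang, \emph{Fundamental gap of convex domains in the spheres}, Amer. J. Math. 142 (2020).

\bibitem{km} Y.-H.~Kim and E.~Milman, \emph{A generalization of Caffarelli's contraction theorem via (reverse) heat flow}, Math. Ann. 354 (2012), 827--862.

\bibitem{kry} N.~V.~Krylov, \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}, Reidel, 1987.

\bibitem{lw} Y.~I.~Lee and A.~N.~Wang, \emph{Estimate of $\lambda_2-\lambda_1$ on spheres}, Chinese J. Math. 15 (1987), 95--97.

\bibitem{ling} J.~Ling, \emph{Estimates on the lower bound of the first gap}, arXiv preprint, April 2004.

\bibitem{ms} M.~Makowski and J.~Scheuer, \emph{Rigidity results, inverse curvature flows and Alexandrov--Fenchel type inequalities in the sphere}, Asian J. Math. 20 (2016), 869--892.

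\bibitem{mil} E.~Milman, \emph{Spectral estimates, contractions and hypercontractivity}, J. Spectr. Theory 8 (2018), 669--714.

\bibitem{sch} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem{sww} S.~Seto, L.~Wang and G.~Wei, \emph{Sharp fundamental gap estimate on convex domains of sphere}, J. Differential Geom. 112 (2019), 347--389.

\bibitem{swyy} I.~M.~Singer, B.~Wong, S.-T.~Yau and S.~S.-T.~Yau, \emph{An estimate of the gap of the first two eigenvalues in the Schr\"odinger operator}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985), 319--333.

\bibitem{tso} K.~Tso, \emph{Deforming a hypersurface by its Gauss--Kronecker curvature}, Comm. Pure Appl. Math. 38 (1985), 867--882.

\bibitem{yz} Q.~H.~Yu and J.~Q.~Zhong, \emph{Lower bounds of the gap between the first and second eigenvalues of the Schr\"odinger operator}, Trans. Amer. Math. Soc. 294 (1986), 341--349.

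\end{thebibliography}

\end{document}
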